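\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Of}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
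\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Monodromy of Automorphic Galois Representations]{Monodromy of Local Galois Representations Arising from Regular Algebraic Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $F$ be a CM field, totally real or imaginary, let $p$ be a prime, and fix an isomorphism $\iota$ from $\Omega=\overline{\Q}_p$ to $\mathbb{C}$. Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_F)$. Harris--Lan--Taylor--Thorne \cite{HLTT} and Scholze \cite{Sch} attach to $\pi$ a continuous semisimple representation
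\[
r_\iota(\pi):G_F\longrightarrow \GL_n(\Omega).
\]

At a finite place $v$ there are two Weil--Deligne representations to compare. One is $\rec^T(\pi_v)$, given by the local Langlands correspondence in Tate's normalization. The other is $\WD(r_\iota(\pi)|_{G_{F_v}})$. It is defined also for $v\mid p$, because A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW1} show that $r_\iota(\pi)$ is de Rham, with the expected distinct Hodge--Tate weights. By Varma \cite{Var} for $v\nmid p$, and by \cite{AHTW1} for $v\mid p$,
\begin{equation}\label{ss}
\iota\WD(r_\iota(\pi)|_{G_{F_v}})^{\mathrm{ss}}\cong\rec^T(\pi_v)^{\mathrm{ss}}.
\end{equation}
Semisimplification forgets the monodromy operator $N$. Our main result restores it.

\begin{theorem}\label{main}
For every $F$, $\pi$, $p$ and $\iota$ as above, and every finite place $v$ of $F$, including the places above $p$,
\[
\iota\WD(r_\iota(\pi)|_{G_{F_v}})^{F\text{-}\mathrm{ss}}\cong\rec^T(\pi_v).
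\]
\end{theorem}

\begin{remark}
This is \cite[Conjecture 1.1.2]{AHTW1} for CM fields. We assume neither self-duality nor irreducibility, and nothing about the residual representation. For conjugate self-dual $\pi$ the theorem follows from the geometry of Shimura varieties \cite{TY,Car1,Car2}. In general, \cite{Var} and \cite{AHTW1} show that the Galois monodromy is at most the automorphic one. Equality has been proved for $v\nmid p$ under hypotheses on the residual representation and on the rank, the weight or the ordinarity of $\pi$ \cite{AN,Yan,Mat}. Those proofs use potential automorphy. In particular \cite{Mat} uses Qian's theorem \cite{Qia2}, which rests on the computation of $N$ for Dwork motives in \cite{Qia1}. Our proof does not use potential automorphy.
\end{remark}

Here are some applications. The second extends a result of Taylor--Yoshida \cite{TY} beyond the self-dual case, and the third is an automorphic counterpart of the theorem of \cite{Qia1}.

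\begin{corollary}\label{cor}
\begin{enumerate}
\item The conductor and the local $L$- and $\epsilon$-factors of $r_\iota(\pi)$ agree with those of $\rec^T(\pi_v)$ at every finite place $v$.
\item If $\pi$ is essentially square-integrable at one finite place, then $r_\iota(\pi)$ is irreducible for every $p$ and $\iota$.
\item Let $v\mid p$ and let $\pi_v$ be an unramified twist of the Steinberg representation. Then $r_\iota(\pi)|_{G_{F_v}}$ is semistable with $N^{n-1}\neq0$. If $\pi$ has weight zero, it is ordinary.
\end{enumerate}
\end{corollary}

The theorem also makes the genericity hypothesis in the vanishing theorem for adjoint Selmer groups of \cite{AHTW2} automatic.

The plan of the proof is as follows. Suppose that $N$ is too small at some place. We tensor with a representation of large dimension $m$ induced from a character, and make a large base change. This gives a cusp form $\Pi$ on $\GL_{nm}$ whose Galois representation is, at very many places, a sum of $m$ copies of the defective one. Patching in characteristic zero puts it in a formal family $Y$. Multiplicity one makes $Y$ a set-theoretic complete intersection, and Galois cohomology shows that $Y$ maps almost equidimensionally to the spaces of local parameters. But these spaces have singularities which no set-theoretic complete intersection can cover.

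That suffices when $r_\iota(\pi)$ is irreducible on all open subgroups. In general the missing monodromy could hide in extensions between constituents. We exclude this by a dimension count, in which a gain of order $m^2$ is set against a loss of order $m$.

The two ingredients are described below. The tensor product device goes back to Harris \cite{Har}, and Matsumoto \cite{Mat} applies it to monodromy in a different way. Our patching follows \cite{CG,Pan,NT,AHTW2}. The use of \'etale cohomology to show that a variety needs many equations is classical; see \cite{BS}. The recent preprints \cite{AHTW1,AHTW2,Hev} are essential inputs. They enter through \eqref{ss}, the Hodge--Tate weights, and Theorem \ref{input}.

\subsection{Local Geometry}

Fix an integer $q>1$. Let $\cX_h$ be the reduced variety over $\Omega$ of pairs $(\Phi,N)\in\GL_h\times M_h$ with $N\Phi=q\Phi N$. The pairs with $N$ of Jordan type $\mu$ form an irreducible set of dimension $h^2$. Its closure $C_\mu$ is an irreducible component of $\cX_h$, and all components arise in this way. Properties of a point are always tested over an algebraic closure of its residue field.

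Let $\sigma=(\Phi,N)$ be a point. Group the eigenvalues of $\Phi$ into \emph{strings}, that is, maximal progressions $\alpha,\alpha q^{-1},\alpha q^{-2},\dots$. Given a string, let $V_t$ be the generalized eigenspace for $\alpha q^{-t}$, and write $\Phi=\alpha q^{-t}(1+X)$ on it. Then $M=(V_t,\,N:V_t\to V_{t+1})$ is a representation of a linear quiver, and $X$ is a nilpotent endomorphism of $M$.

The indecomposable quiver representations are the \emph{segments}. In each dimension vector there is a unique \emph{rigid} representation. It is characterized by having a dense orbit, or by $\Ext^1(M,M)=0$, or by no two of its segments being linked in the sense of Zelevinsky. Put
\[
e(\sigma)=\sum_{\text{strings}}\dim\Ext^1(M,M),
\]
and let $\mu(\sigma)$ be the Jordan type that $N$ would have if every $M$ were rigid. It depends only on the characteristic polynomial of $\Phi$.

\begin{definition}
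The point $\sigma$ is \emph{special} if on one of its strings $X=0$ and $M=\Delta^{\oplus2}\oplus\Delta'^{\oplus2}$, where $\Delta,\Delta'$ are linked segments.
\end{definition}

\begin{theorem}\label{local}
Let $\sigma$ be a point of $\cX_h$.
\begin{enumerate}
\item The component $C_{\mu(\sigma)}$ contains $\sigma$ and is geometrically unibranch there.
\item For each $n$ there is a constant $c(n)$ with the following property. Suppose that every string of $\sigma$ has at most $n$ eigenvalues and satisfies $X^n=0$, and that $e(\sigma)>c(n)h$. Then $\sigma$ lies in the closure of the special points of $C_{\mu(\sigma)}$. Their special string may be required to avoid any given finite union of cosets of $q^{\Z}$.
\end{enumerate}
\end{theorem}

A special point gives rise to the cone over the Grassmannian $\mathrm{Gr}(2,5)$. This is the singularity referred to above.

\subsection{The Patched Family}

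Suppose that Theorem \ref{main} fails at a place above a prime $\ell$, possibly equal to $p$. Let $\Pi$ be the auxiliary cusp form of Lemma \ref{aux}. It has rank $\nu=nm$ and lives over a CM field of degree $2d$.

\begin{theorem}\label{family}
There is a closed subscheme $Y$ of the spectrum of a power series ring over $\Omega$, carrying a pseudocharacter which deforms $r_\iota(\Pi)$, such that:
\begin{enumerate}
\item $Y$ is set-theoretically defined by $d\nu-1$ equations;
\item at each place above $\ell$, the partition $\mu$ is constant on $Y$;
\item each point of $Y$ is special at a number of places above $\ell$ which is bounded independently of $d$.
\end{enumerate}
\end{theorem}

The precise statements are Theorem \ref{patch} and Proposition \ref{nospecial}. The latter comes from a general estimate for codimensions in $Y$, Theorem \ref{bound}, which we also use for the reducible case.

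\section{Geometry of Weil--Deligne Representations}

Partitions are ordered by dominance, and $\cup$ denotes concatenation. A quiver representation is determined by the ranks of the maps $V_t\to V_{t'}$, and all of these are maximal for the rigid one. This gives the first two of the following facts.

\begin{itemize}
\item[(F1)] The Jordan type of $N$ is at most $\mu(\sigma)$, with equality exactly when $e(\sigma)=0$. At the generic point of $C_\mu$ we have $\mu(\sigma)=\mu$.
\item[(F2)] We have $\mu(\sigma_1)\cup\mu(\sigma_2)\le\mu(\sigma_1\oplus\sigma_2)$, and $\mu(\sigma')\le\mu(\sigma)$ if $\sigma'$ specializes to $\sigma$. If $\mu_i'\le\mu_i$ for all $i$ and $\bigcup\mu'_i=\bigcup\mu_i$, then $\mu_i'=\mu_i$ for all $i$.
\item[(F3)] Let a superscript $(j)$ denote the generalized $q^{-j}$-eigenspace of $\mathrm{Ad}\,\Phi$. Then $e(\sigma)=\dim M_h^{(1)}/[N,M_h^{(0)}]$. The cokernel of the derivative of the equation $N\Phi=q\Phi N$ is a quotient of this space. So near $\sigma$ the variety $\cX_h$ embeds in a smooth variety of dimension $h^2+e(\sigma)$.
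\end{itemize}

\begin{proof}[Proof of Theorem \ref{local}]
We work over an algebraically closed field of definition of $\sigma$.

(1) By Hensel's lemma the decomposition into the $V_t$ extends to an \'etale neighbourhood. So near $\sigma$ the variety $\cX_h$ is smoothly equivalent to a product, over the strings, of varieties $\mathcal I$ of pairs $(N,X)$. Here $N$ is a quiver representation on fixed spaces $V_1,V_2,\dots$, and $X$ is any endomorphism of it. The component $C_{\mu(\sigma)}$ corresponds to the product of the closures $\mathcal I^\circ$ of the loci where $N$ is rigid. We must show that a point of $\mathcal I$ with $X$ nilpotent is a unibranch point of $\mathcal I^\circ$.

We use Zelevinsky's embedding \cite{Zel}. Put $V=\bigoplus V_t$ and $D_t=V_1\oplus\dots\oplus V_t$, and let $P$ be the stabilizer of the flag $D$. The flags $D'$ with $D'_t\subset D_t$ and $\dim D'_t=\dim D_{t-1}$ form an irreducible projective variety with an open $P$-orbit. Let $\mathcal J$ be the variety of pairs $(D',X)$ with $X\in\End V$ preserving $D$ and $D'$. Let $\mathcal J^\circ$ be the closure of its part over the open orbit.

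Setting $D'_t=(1-N)D_{t-1}$ defines a map $\mathcal I\to\mathcal J$. On the open set where $V_t\to D_t/D'_t$ is bijective for all $t$, the spaces $D_t/D'_t$ with their natural maps define a retraction to $\mathcal I$. The rank of $V_t\to V_{t'}$ is $\dim D_t-\dim(D_t\cap D'_{t'})$. So both maps respect the parts marked $\circ$. A retract of a domain is a domain, so it suffices to treat $\mathcal J^\circ$.

Consider triples consisting of two full flags and an endomorphism preserving both. Let $\mathfrak X_w$ be the closure of the locus where the flags have relative position $w$. By \cite[Theorems 2.3.6 and 2.4.7]{BHS}, it is normal and contains every triple with nilpotent endomorphism and relative position at most $w$. Take for $w$ the generic relative position of refinements of the pairs $(D,D')$. Forgetting the refinements maps $\mathfrak X_w$ properly onto $\GL(V)\times^P\mathcal J^\circ$.

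Let $(D',X)\in\mathcal J$ with $X$ nilpotent. Every pair of $X$-stable refinements of $D$ and $D'$ lies in $\mathfrak X_w$. These pairs form a product of Springer fibres, which is nonempty and connected. Hence the point lies in $\mathcal J^\circ$, and the normalization has only one point above it. (Wu \cite{Wu} argues in the same way when one flag is full.)

(2) Choose a string with $\dim\Ext^1(M,M)>c(n)\dim M$. Let $\mathfrak G$ be the set of segments occurring in the rigid representation with the dimension vector of $M$. Let $\mathfrak M$ be the monoid of representations whose dimension vector is a sum of dimension vectors of members of $\mathfrak G$. By Gordan's lemma $\mathfrak M$ is finitely generated, and for given $n$ there are only finitely many possible $\mathfrak G$. The rigid members of $\mathfrak M$ are sums of members of $\mathfrak G$, so there are no extensions between them.

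Write $M$ as a sum of generators. If the non-rigid generators occurred with bounded multiplicity, $\dim\Ext^1(M,M)/\dim M$ would be bounded. So, if $c(n)$ is large, some non-rigid generator $M_0$ occurs with multiplicity as large as we wish.

List the segments $\Delta_a$ of $M_0^{\oplus2}$. We claim that there are maps $i_a:\Delta_a\to M$ and $p_a:M\to\Delta_a$ such that $p_ai_a=1$ and all other composites $p_aX^ji_b$ with $j\geq0$ vanish. Suppose that they have been chosen for $b<a$. The conditions involving these $b$ define $X$-stable subspaces $I\subset\Hom(\Delta_a,M)$ and $I'\subset\Hom(M,\Delta_a)$ of bounded codimension. The composition pairing on the whole spaces has rank equal to the multiplicity of $\Delta_a$ in $M$, so it is nonzero on $I'\times I$. Choose $i_a\in I$ whose class modulo the annihilator of $I'$ is nonzero and killed by $X$. Then choose $p_a\in I'$ with $p_ai_a=1$. This proves the claim.

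The idempotent $\varepsilon=\sum i_ap_a$ satisfies $\varepsilon X^j\varepsilon=0$ for $j\ge1$. Put $M'=\sum_{j\ge1}X^j\varepsilon M$ and $M''=\varepsilon M\oplus M'$. For a scalar $x\neq0$, the endomorphism $X+x\varepsilon$ is nilpotent on $M'$ and on $M/M''$, and acts as $x$ on $M''/M'\cong M_0^{\oplus2}$. So $\sigma$ is a limit of points having a separate string which carries $M_0^{\oplus2}$ with $X=0$.

Replacing two linked segments by their union and intersection is a generization, and repeating this leads to the rigid representation. Stopping one step before the end, we deform $M_0$ to $\Delta\oplus\Delta'\oplus M_1$, where $\Delta,\Delta'$ are linked and $(\Delta\cup\Delta')\oplus(\Delta\cap\Delta')\oplus M_1$ is rigid. Finally, we move the eigenvalues on $M_1^{\oplus2}$ to other strings. The resulting points are special. All pieces belong to $\mathfrak M$, so $\mu$ has not changed, and by (1) these points lie in $C_{\mu(\sigma)}$. The last assertion holds because $x$ can be taken general.
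\end{proof}

Next we describe the singularity. Put
\[
\cG=\{(X_0,X_1,Z)\in\mathfrak{sl}_2\times\mathfrak{sl}_2\times M_2:\ ZX_0=X_1Z,\ \det X_0=\det X_1\}.
\]
The determinant form identifies $\wedge^2M_2$ with $\mathfrak{so}_4=\mathfrak{sl}_2\times\mathfrak{sl}_2$. An element $(\omega,Z)$ of $\wedge^2(M_2\oplus\Omega)=\wedge^2M_2\oplus M_2$ is decomposable if and only if $\omega\wedge Z=0$ and $\omega\wedge\omega=0$. Up to signs these are the equations of $\cG$. So $\cG$ is the affine cone over $\mathrm{Gr}(2,5)$, and it is normal of dimension $7$.

\begin{lemma}\label{cone}
Let $\Of$ be a complete regular local ring with algebraically closed residue field of characteristic zero. Let $Z\subset\Spec\Of$ be the reduced subscheme defined by $l$ elements of the maximal ideal $\m$. Suppose that $Z$ has a finite surjective morphism to the completion of $\cG^t$ at its vertex, taken over the same residue field. Then $\dim\Of-l\le5t$.
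\end{lemma}

\begin{proof}
We use \'etale cohomology with coefficients in $\Z/\ell'$, for a large prime $\ell'$. The complement of $Z$ is covered by $l$ affine open sets, each of cohomological dimension at most $\dim\Of$ \cite[XIX]{SGA4}. By duality, $H^i_{\m}(Z)=0$ for $i<\dim\Of-l$; see \cite[XIV]{SGA2}.

The Grassmannian has $b_2=1$ and $b_4=2$. So the Gysin sequence gives $H^5_{0}(\cG)=H^4(\cG\smallsetminus0)\ne0$, and hence $H^{5t}_0(\cG^t)\ne0$. Completion does not change this group. Some irreducible component of $Z$ surjects onto the completion of $\cG^t$, which is normal. If $\ell'$ does not divide the degree, the trace map shows that pullback to this component is injective. Thus $H^{5t}_\m(Z)\neq0$.
\end{proof}

The last lemma of this section concerns extensions. Let $W=W_1\oplus\dots\oplus W_k$ be a vector space, and let $\preceq$ be a partial order on the indices. Put $\n_{ij}=\Hom(W_j,W_i)$ and $\n=\bigoplus_{i\prec j}\n_{ij}$. Fix a block diagonal point $\sigma_0=(\Phi_0,N_0)$ of $\cX_{\dim W}$, and let $\cS$ be the variety of points of $\cX_{\dim W}$ congruent to $\sigma_0$ modulo $\n$. Let $H_{ij}$ be the cokernel of the linearization $\n_{ij}^2\to\n_{ij}$ of the equation $N\Phi=q\Phi N$ at $\sigma_0$.

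\begin{lemma}\label{link}
Every component of $\cS$ has dimension at least $\dim\n$. If $H_{ij}=0$ for all $i\prec j$, then all points of $\cS$ have the same quiver representations as $\sigma_0$. Otherwise there is a pair $i\prec j$ with $H_{ij}\neq0$ such that every component has dimension at least $\dim\n+\dim H_{ij}$.
\end{lemma}

\begin{proof}
There are $2\dim\n$ variables and $\dim\n$ equations, which gives the first assertion.

The space $H_{ij}$ is the cokernel of a nilpotent operator on $\n_{ij}^{(1)}/[N_0,\n_{ij}^{(0)}]$, so it vanishes only if this quotient does. Suppose that all $H_{ij}$ vanish, and take a point of $\cS$. Conjugating by $1+\n$, we make the semisimple parts of $\Phi$ and $\Phi_0$ equal. Conjugating by $1+\n^{(0)}$, one block at a time, we then make $N=N_0$.

Otherwise choose $i\prec j$ with $H_{ij}\ne0$ and with the interval $[i,j]$ minimal. Let $\cS'$ be the analogue of $\cS$ for this interval, and let $\cS''$ be the analogue in which the corner $\n_{ij}$ is also divided out. By the previous argument every point of $\cS''$ is conjugate to one with $N=N_0$. Such a point lifts to $\cS'$, with zero corner. The equation in the corner is affine with constant linear part. Therefore $\cS'$ is the product of $\cS''$ and an affine space of dimension $\dim\n_{ij}+\dim H_{ij}$. In $\cS''$, and in passing from $\cS'$ to $\cS$, there are twice as many variables as equations. The bound follows.
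\end{proof}

\section{Existence of the Patched Family}

From now on we suppose that Theorem \ref{main} fails for some $\pi$, at a place $v_0$ above a prime $\ell$. We write $r=r_\iota(\pi)$, and keep this name for its restrictions and Tate twists. The letter $F$ will now denote the auxiliary field of the next lemma. We write $R|_v$ for the Weil--Deligne representation at $v$ of a Galois representation $R$.

\begin{lemma}\label{aux}
There are a constant $C$ and a finite set of primes $\cP\ni p,\ell$ with the following property. For every sufficiently large prime $m$ there are imaginary CM fields $F$, of arbitrarily large degree $2d$, together with a Galois extension $F'/F$ of degree at most $C$, a finite set $S$ of finite places, and a regular algebraic cuspidal representation $\Pi$ of $\GL_\nu(\mathbb A_F)$, $\nu=nm$, such that:
\begin{enumerate}
\item $R=r_\iota(\Pi)$ equals $r\otimes I$, where $I=\Ind_{G_K}^{G_F}\chi$ for a character $\chi$ and a cyclic extension $K/F$ of degree $m$ not contained in $F'(\mu_{p^\infty})$. The Zariski closure of $r(G_{F'})$ is connected. At each embedding, the gaps between Hodge--Tate weights of $I$ exceed all gaps between those of $r$.
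\item $S$ consists of the places above $\cP$ and a pair of conjugate auxiliary places, and $|S|\le Cd$. Outside $S$, both $\Pi$ and $F'$ are unramified. Each $v\in S$ splits completely in $F'$, and $\Pi_v$ is Iwahori-spherical.
\item For $v\mid\ell$ the representation $I|_v$ is trivial. At least $d/C$ of these places are \emph{defective}, meaning that $e(r|_v)>0$. For the other places $v$ above $\cP$, at most $n^2m$ ordered pairs of Frobenius eigenvalues of $R|_v$ have ratio $q_v$.
\item Every prime below $S$ or ramified in $F$ splits in an imaginary quadratic subfield of $F$. The $p$-adic places of $F^+$ have local degree less than $d/4$. The auxiliary places have odd residue characteristic unramified in $F$, and $\Pi$ is unramified there.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a Frobenius-semisimple Weil--Deligne representation generic if it has no nonzero map to its Tate twist. For trivial inertial action this means $e=0$. The representation $\rec^T(\pi_{v_0})$ is generic, and a generic representation is determined by its semisimplification. By \eqref{ss}, the Frobenius semisimplification of $r|_{v_0}$ is therefore not generic. This persists over all finite extensions.

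Let $F_0$ be the original field, and let $F_0'$ be the extension cut out by the component group of the Zariski closure of $r$. Any character by which $r$ is a self-twist is trivial on $G_{F_0'}$. So solvable base change \cite{AC} to a field linearly disjoint from $F_0'$ preserves cuspidality. The solvable CM extensions below, with prescribed local behaviour and linear disjointness, exist by \cite[Lemma 4.1.2]{CHT}.

Let $\cP$ consist of $p$, $\ell$ and the primes below the ramification of $\pi$. Choose a solvable CM extension $F_1/F_0$, disjoint from $F_0'$, such that $\pi_{F_1}$ is Iwahori-spherical, the places above $\cP$ split completely in $F_0'F_1/F_1$, and $F_1$ contains an imaginary quadratic field $E_0$ in which $\ell$ is inert. The constant $C$ depends only on these choices.

Let $m$ be a large prime. Let $L/\Q$ be cyclic of degree $m$ and split above $\cP$. Choose an algebraic Hecke character $\chi_0$ of $E_0L$ with opposite weights at conjugate embeddings, the $m$ weights over each embedding of $E_0$ being far apart. Its infinity type is trivial on $L^\times$, and the places above $\ell$ are inert over $L$. So its local components above $\ell$ have finite order.

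By the Grunwald--Wang theorem we may twist $\chi_0$ by a character of finite order so that its components above $\ell$ are trivial and its other components above $\cP$ are unramified. We may also multiply the Frobenius values of the latter by arbitrary roots of unity. Let $I$ be the Galois representation of $E_0$ induced from $\chi_0$. With suitable roots of unity, at the places of $F_1$ above $\cP\smallsetminus\{\ell\}$, two eigenvalues of $r\otimes I$ have ratio $q_v$ only if they involve the same one of the $m$ eigenvalues of $I$.

Finally, take a solvable CM extension $F/F_1$ of large degree, disjoint from $F_0'F_1L$ and split above $\cP$, over which $I$ is unramified outside $\cP$. Adjoining three imaginary quadratic fields split above $\cP$, as in \cite[\S6.5]{ACC}, we obtain the first condition in (4). Put $F'=F_0'F$ and $K=FL$, and choose the auxiliary places above a prime which splits completely in $F'$. Since $m$ is large, it does not divide $p[F'(\mu_p):F]$, so $K\not\subset F'(\mu_{p^\infty})$. Let $\Pi$ be the suitably normalized automorphic induction of the twist of $\pi_K$ by $\chi_0\circ N_{K/E_0L}$. The Galois conjugates of this twist have distinct weights, so $\Pi$ is cuspidal. It is regular algebraic by the choice of the weights.
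\end{proof}

A quantity is called \emph{bounded}, or $O(1)$, if it is bounded in terms of $n$, $m$ and $C$ alone. Write $r|_{G_{F'}}=r_1\oplus\dots\oplus r_k$ with $r_i$ irreducible of dimension $n_i$. Put $R_i=r_i\otimes I$ and $\nu_i=n_im$. For $v\mid\ell$, let $\mu_v$ be the Jordan type of the monodromy operator of $\rec^T(\Pi_v)$.

We now recall what is known about torsion classes. Let $\Of$ be the ring of integers of a large finite extension $E/\Q_p$. Let $\cV$ be the $\Of$-local system attached to the weight of $\Pi$ on the locally symmetric spaces $X_U$ of $\GL_\nu/F$. We take $U$ maximal outside $S$ and Iwahori in $S$, except for a principal congruence subgroup at one auxiliary place.

A \emph{Taylor--Wiles set} $Q$ is a finite set of places $u\notin S$, above primes split completely in $F$, such that $q_u\equiv1\bmod p$ and $R(\mathrm{Frob}_u)$ has distinct eigenvalues. Let $U_0(Q)$ be the corresponding level with Iwahori subgroups at $Q$. Let $U_1(Q)$ be its subgroup with quotient $\Delta_Q=\prod_u k(u)^\times(p)^\nu$. Let $t_{u,i}$ be the characters of $F_u^\times$ with values in the Hecke algebra defined in \cite[\S2.2]{ACC}. For $v\mid\ell$, let $P_v$ be the polynomial over the centre of the Iwahori--Hecke algebra which interpolates the characteristic polynomials of Frobenius on $\rec^T$.

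Let $\T(Q,a)$ be the algebra of endomorphisms of $H^*(X_{U_1(Q)},\cV/p^a)$ generated by the unramified Hecke operators, the values of the $t_{u,i}$, and fixed $p$-power multiples of the coefficients of the $P_v$. We localize it at the maximal ideal attached to $\overline R$.

Let $\cR_Q$ and $\cR_v$ be the deformation rings of the group determinant of $\overline R$ on $G_{F,S\cup Q}$ and on $G_{F_v}$. Let $\cR^{\mathrm{st}}_Q$ be the semistable quotient of $\cR_Q$ in the sense of \cite{WWE}. It classifies the determinants admitting a Cayley--Hamilton representation whose finite quotients are, at each place above $p$, subquotients of lattices in semistable representations with weights in a fixed large interval. For $v\mid\ell$, let $P^{\mathrm{Gal}}_v$ be a polynomial over $\cR_v[1/p]$ giving the characteristic polynomial of Frobenius on the Weil--Deligne representation. When $\ell=p$, this is required on semistable families with the Hodge--Tate weights of $R$; such interpolation is part of the theory of \cite{AHTW1}.

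\begin{theorem}[\cite{Sch,Hev,AHTW1,AHTW2}]\label{input}
After twisting $\Pi$ by a power of the norm, there are an integer $c_0$ and an unramified Hecke operator $\delta$, with nonzero eigenvalue on $\Pi$, such that the following holds for all $a$ and all $Q$ avoiding the places occurring in $\delta$. There are an ideal $J\subset\T(Q,a)$ with $J^{c_0}=0$ and a homomorphism $\psi:\cR_Q\to\T(Q,a)/J$ for which:
\begin{enumerate}
\item characteristic polynomials of Frobenius outside $S\cup Q$ are the usual Hecke polynomials;
\item for $u\in Q$ and $g\in W_{F_u}$, the characteristic polynomial of $g$ has roots $t_{u,i}(\mathrm{Art}^{-1}g)$;
\item $(p\delta\psi(x))^{c_0}=0$ for all $x\in\ker(\cR_Q\to\cR_Q^{\mathrm{st}})$;
\item for $v\mid\ell$, each coefficient $x$ of a fixed $p$-power multiple of $\psi(P_v^{\mathrm{Gal}})-P_v$ satisfies $(p\delta x)^{c_0}=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
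The wording is ours, and is meant to be weak enough not to depend on the normalization of integral structures. Parts (1)--(3) are the compatibilities used for patching in \cite[\S4]{AHTW2}. For $\ell\ne p$, part (4) follows from \cite[Theorem 1.6]{Hev}. For $\ell=p$ it is the torsion version of \eqref{ss}, valid up to bounded $\delta$-torsion, from \cite[\S5]{AHTW1}. That last input is needed only for the case $v\mid p$ of Theorem \ref{main}.
\end{remark}

Fix a finite Galois extension $F''/F$, unramified outside $S$, which contains $F'(\mu_p)$ and over which $\overline R^{\mathrm{ss}}$ is trivial. Let $G_Q$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F''$ unramified outside $S\cup Q$. Let $G'$ be the image of $G_{F'}$ in $G_\varnothing$, and let $G_\infty$ be the image of $G_{F'(\mu_{p^\infty})}$. An element is \emph{regular} if it has distinct eigenvalues on $R$.

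\begin{lemma}\label{TW}
The $R_i$ are irreducible and pairwise non-isomorphic on $G_\infty$. Moreover, there are finitely many regular elements $\gamma_u\in G_\infty$ with the following property. Let $\Lambda$ be an $\Omega$-algebra of dimension at most $2\nu^2$, spanned by a continuous representation $G'\to\Lambda^\times$. Suppose that $\Lambda$ has semisimple quotient $\prod_i\End R_i$, and that $\varepsilon\Lambda\varepsilon=\Omega\varepsilon$ for each primitive idempotent $\varepsilon$. Let $G'$ act by conjugation. Then the classes in $H^1(G',\Lambda^*(1))$ which are trivial on each $\gamma_u$ form a space of bounded dimension.
\end{lemma}

\begin{proof}
(i) \emph{Every coset of every open subgroup of $G_\infty$ contains a regular element.} Let $\mathbf G$ be the identity component of the Zariski closure of $G_{F'K}$ in the sum of $r$, the conjugates $\chi^s$ of $\chi$, and the cyclotomic character $\epsilon$. Let $\mathbf G_\infty$ be the analogous group for $G_\infty$. It contains the derived group of $\mathbf G$. A de Rham character of the cyclotomic tower is a power of $\epsilon$ up to finite order. So the characters of $\mathbf G/\mathbf G_\infty$ are rational multiples of $\epsilon$.

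Let $\mathbf T$ be a maximal torus of $\mathbf G$, and let $\mathbf T_\infty=\mathbf T\cap\mathbf G_\infty$. The Hodge--Tate cocharacter shows that the weights of $\mathbf T$ on $R$ are distinct. Suppose that two of them agreed on $\mathbf T_\infty$. Their difference would be $a\epsilon$ with $a\in\Q$, and the same cocharacter shows that $a$ is a nonzero integer. Then two Satake parameters of $\Pi$ at some place $u$ would have ratio $q_u^a$, contradicting \cite{JS}. So the weights are distinct on $\mathbf T_\infty$.

In particular the $r_i\otimes\chi^s$ are irreducible and pairwise distinct for $\mathbf G_\infty$. Since $G_\infty$ permutes the $\chi^s$ transitively, the first assertion of the lemma follows.

Let $g\in G_\infty$. As $r(G_{F'})$ has connected closure, $r(g)$ is the product of a central element $x$ and an element of the derived group. So the closure of any coset containing $g$ contains $(x\otimes I(g))R(t)$ for all $t\in\mathbf T_\infty$. If $g$ fixes $K$, this is diagonal in the weight basis, and it is regular for general $t$. If not, the eigenvalues of $I(g)I(t)$ form a coset of $\mu_m$. Then it suffices that $(x\,r(t))^m$ have distinct eigenvalues, which again holds for general $t$.

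(ii) \emph{$G_\infty$ spans $\Lambda$.} Its span $\Lambda'$ surjects onto the semisimple quotient, is normalized by $G'$, and contains the primitive idempotents $\varepsilon_a$ attached to a regular element. Write $g\in G'$ as $g'\exp(y)$, with $g'\in\Lambda'^\times$ and $y$ in the radical. Then $[y,\Lambda']\subset\Lambda'$. Since $\varepsilon_ay\varepsilon_a=0$, we get $y=\sum_{a\ne b}\varepsilon_a[y,\varepsilon_b]\in\Lambda'$. Hence $g\in\Lambda'$.

(iii) To a cocycle $\xi$ attach the function $g\mapsto\langle\xi(g),g\rangle$ on $G'$. It is a matrix coefficient of a representation of bounded dimension, whose constituents lie in a fixed finite set. Since $G'$ is topologically finitely generated, all such coefficients span a finite-dimensional space. Choose the $\gamma_u$ so that a function in this space which vanishes at them vanishes at all regular elements of $G_\infty$.

If $\xi$ is trivial on each $\gamma_u$, its function vanishes at the $\gamma_u$. By (i), the identity $\langle w,g\rangle=0$ then holds on the Zariski closure $\mathbf H$ of $\{(\xi(g),g):g\in G_\infty\}$ in $\Lambda^*\rtimes\Lambda^\times$. If $(w,1)\in\mathbf H$, it follows that $\langle w,g\rangle=0$ for all $g\in G_\infty$, so $w=0$ by (ii). Thus $\xi|_{G_\infty}$ is an algebraic cocycle of the Zariski closure of $G_\infty$ in $\Lambda^\times$. Such classes form a space of dimension at most $(\dim\Lambda)^2$. Restriction to $G_\infty$ has kernel of dimension at most $\dim\Lambda$.
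\end{proof}

Fix such elements $\gamma_u$, and let $Q$ now denote the set of indices $u$. By the Chebotarev density theorem there are Taylor--Wiles sets $Q_b$, $b\ge1$, indexed by $Q$, whose Frobenius elements converge to the $\gamma_u$ and whose norms are $1$ modulo $p^b$. We may make them eventually avoid any given finite set of places. Fix a nonprincipal ultrafilter $\cU$ on the indices $b$; ``most'' refers to $\cU$.

The kernel of $G_{Q_b}\to G_\varnothing$ is normally generated by $|Q|$ elements. So the $G_{Q_b}$ are quotients of one finitely generated, virtually pro-$p$ group $\widetilde\Gamma$, compatibly with their maps to $G_\varnothing$. Let $\Gamma$ be the quotient of $\widetilde\Gamma$ whose finite quotients are those factoring through $G_{Q_b}$ for most $b$. Let $\Gamma'$ be the preimage of $G'$ in $\Gamma$.

Taking limits along $\cU$ gives maps $G_{F_v}\to\Gamma'$ for $v\in S$. It also gives commuting elements $\phi_u,\tau_u\in\Gamma'$, from Frobenius lifts and generators of tame inertia. The $\phi_u$ map to the $\gamma_u$, and the $\tau_u$ normally generate the kernel of $\Gamma\to G_\varnothing$.

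For a finite $p$-primary module $W$ we have $H^1(\Gamma,W)=H^1(G_{F,S\cup Q_b},W)$ for most $b$. Now let $W$ be a finite-dimensional continuous representation of $\Gamma$, with subspaces $\mathcal L_v\subset H^1(F_v,W)$ for $v\in S$. Apply the Greenberg--Wiles formula to a lattice modulo $p^a$, divide by $a$, and let $a\to\infty$. We obtain
\begin{equation}\label{GW}
\begin{split}
h^1_{\mathcal L}(\Gamma,W)\le{}& h^0(\Gamma,W)+h^1_Q(\Gamma,W^*(1))-d\dim W\\
&+\sum_{v\in S}\bigl(\dim\mathcal L_v-h^0(F_v,W)\bigr)+\sum_{u\in Q}\dim W_{\langle\phi_u,\tau_u\rangle}.
\end{split}
\end{equation}
Here $H^1_{\mathcal L}$ imposes no condition at $Q$, and $H^1_Q$ consists of the classes which are trivial on each group $\langle\phi_u,\tau_u\rangle$.

\begin{theorem}\label{patch}
There are a reduced quotient $A$ of $\Sb=\Omega[[s_{u,i}:u\in Q,\,1\le i\le\nu]]$ and a pseudocharacter $T:\Gamma\to A$ lifting $\tr R$ with the following properties. Put $Y=\Spec A$ and $\cE=A[\Gamma']/\ker(T|_{\Gamma'})$.
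\begin{enumerate}
\item $Y$ is set-theoretically defined by $d\nu-1$ equations.
\item There are $\alpha_{u,i}\in A$ such that $T(\phi_u^a\tau_u^{a'})=\sum_i\alpha_{u,i}^a(1+s_{u,i})^{a'}$ for all $a,a'\geq0$.
\item $\cE$ is finite over $A$. Each $\cE/\m_A^f\cE$ is a continuous representation of $\Gamma'$, semistable at every $v\in S$. There are elements $\Phi_v,N_v\in\cE$ which give the Weil--Deligne representation at $v$ of every $\cE$-module of finite length.
\item For $v\mid\ell$, the characteristic polynomial of $\Phi_v$ has invariant $\mu$ equal to $\mu_v$ at every point of $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
We proceed in four steps.

(i) \emph{The patched module.} Let $C_b$ be a complex of finite free $\Of[\Delta_{Q_b}]$-modules, of length independent of $b$, which computes the localized cohomology of $\cV$ at level $U_1(Q_b)$. Put $\Sb_E=E[[s_{u,i}]]$, and identify the $1+s_{u,i}$ with generators of $\Delta_{Q_b}$. For an $\Sb_E$-module $W$ of finite length, with a stable lattice $W^\circ$, let $H^*(W)$ be the cohomology of the complex of Banach spaces
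\[
\Bigl(\varprojlim_a\prod_{\cU}C_b\otimes_{\Of[\Delta_{Q_b}]}W^\circ/p^a\Bigr)[1/p].
\]
This is a cohomological functor. Sequences of Hecke operators act on it, and so does the Hecke algebra $\mathcal H$ of $U_S$ over $E$.

Take $W=E$. Since the norms of the places in $Q_b$ tend to $1$, the Iwahori--Hecke algebras there give an action of $E[\Z^\nu\rtimes\mathfrak S_\nu]^{\otimes Q}$ on $H^*(E)$. Restriction and trace identify the invariants of the symmetric groups with the localized cohomology $H^*(X_U,\cV)[1/p]$. After inverting the discriminant, this algebra is a matrix algebra over its centre, in which the projector onto the invariants has rank one. So a power of the discriminant has finite rank on $H^*(E)$.

The centre acts on the $\Pi$-part of $H^*(X_U,\cV)[1/p]$ through the characteristic polynomials of the $R(\gamma_u)$, which have distinct roots. Order these roots. We get an operator $\theta$, a polynomial in the $t_{u,i}$ and in finitely many fixed unramified operators, which acts on $H^*(E)$ as a projector onto a copy of the $\Pi$-part. By d\'evissage, $\theta(\theta-1)$ is nilpotent on every $H^*(W)$. The generalized $1$-eigenspaces $H^*_\Pi(W)$ form a cohomological functor with finite-dimensional values.

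The $\Pi$-part of the cohomology is cuspidal, by Franke's theorem and \cite{JS}. It is $\Pi^U$ tensored with an exterior algebra on $d\nu-1$ generators; see \cite[\S2.4]{ACC}. Let $i_0$ be its top degree. Then $H^{i_0}_\Pi$ is right exact, so $H_\Pi^{i_0}(W)=\cM\otimes W$ for a finite $\Sb_E$-module $\cM$ with $\cM\otimes E=\Pi^U$. The long exact sequences for $\Sb_E/\m^f\to E$ show that
\[
\dim\mathrm{Tor}_1(\cM,E)\le\dim H_\Pi^{i_0-1}(E)=(d\nu-1)\dim\Pi^U.
\]

(ii) \emph{Multiplicity one.} The $\mathcal H$-module $\Pi^U$ is absolutely irreducible, say of dimension $D$. So the image of $\Sb_E\otimes\mathcal H$ in $\End\cM$ is $M_D(E)$ modulo its radical. Lifting matrix units gives $\cM=(\Sb_E/\mathfrak a)^D$ for an ideal $\mathfrak a$, and shows that this image is $M_D(\Sb_E/\mathfrak a)$. By (i), $\mathfrak a$ is generated by $d\nu-1$ elements. Put $A_E=(\Sb_E/\mathfrak a)_{\mathrm{red}}$ and $A=(\Sb/\mathfrak a\Sb)_{\mathrm{red}}$. Then (1) holds.

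(iii) \emph{The pseudocharacter.} Sequences of operators of the kind generating $\T(Q_b,b)$ commute with $\mathcal H$, so they act on $\cM$ through $\Sb_E/\mathfrak a$. The element $p\delta$ is a unit there. An endomorphism of $C_b/p^b$ which is zero on cohomology has a power, with exponent independent of $b$, which is null-homotopic. We therefore get a homomorphism
\[
\mathbf T=\prod_b\T(Q_b,b)/J\longrightarrow A_E
\]
which kills every sequence $(x_b)$ with $(p\delta x_b)^{c_0}=0$ for all $b$.

Its image modulo $\m^f$ is a finite $\Of$-algebra $A_f^\circ$. Indeed, $H_\Pi^{i_0}(W)$ is the quotient of the Banach space of cocycles by the image of a bounded operator. That image has finite codimension, so it is closed. The unit ball therefore gives a lattice which is stable under all sequences of integral operators.

Let $\widetilde\cR$ be the deformation ring of the residual determinant on $\widetilde\Gamma$. It is noetherian, and Theorem \ref{input} gives maps $\widetilde\cR\to\mathbf T\to A_E$. Let $I_b$ be the kernel of $\widetilde\cR\to\cR^{\mathrm{st}}_{Q_b}$. We claim that $\widetilde\cR\to A_f^\circ/p^a$ kills $I_b$ for most $b$. If not, choose $x_b\in I_b$ with nonzero image, and let $x$ be their limit. For each $j$ we have $x-x_b\in\m_{\widetilde\cR}^j$ for most $b$, and this ideal is finitely generated. By Theorem \ref{input}(3), the image of $x$ lies in $\m_{\widetilde\cR}^jA_f^\circ$ for all $j$, so it is zero. But modulo $p^a$ it equals the image of $x_b$ for most $b$, a contradiction.

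Hence the determinant factors through $\Gamma$, and it is semistable modulo each $(\m^f,p^a)$. Let $T$ be its trace. Parts (1) and (2) of Theorem \ref{input} show that $T$ lifts $\tr R$ and satisfies (2).

The finiteness of $\cE$ follows from \cite[Theorem 1.4.4]{BC}. By the Artin--Rees lemma, $\cE/\m^f\cE$ is a quotient of the faithful algebra of $T|_{\Gamma'}$ modulo a higher power of $\m$. That algebra is a subquotient of the faithful algebra of $T$, which is continuous, and is semistable above $p$ by Liu's theorem \cite{Liu}. At $v\nmid p$, inertia acts unipotently because it does so on $R$.

For $v\nmid p$, take for $\Phi_v$ a Frobenius lift and for $N_v$ the logarithm of a tame generator. For $v\mid p$, the functor $\WD$ on $\cE$-modules of finite length is exact and preserves dimensions. It is therefore given by tensoring with a free right $\cE$-module of rank one. A choice of generator yields $\Phi_v$ and $N_v$. This proves (3).

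(iv) \emph{The local type.} Let $v\mid\ell$. By Theorem \ref{input}(4), $P_v$ and $P_v^{\mathrm{Gal}}$ have the same image in $A$. This image is the characteristic polynomial of $\Phi_v$. Indeed, $A$ is reduced, so this can be checked along maps $A\to\Omega[[t]]$, where $T|_{\Gamma'}$ is the trace of a representation of $\cE$.

By (ii), the fibre of $\cM$ at a point $y$ is an absolutely irreducible $\mathcal H$-module. Let $\pi_y$ be its factor at $v$. The finite Hecke algebra is semisimple, so it has the same constituents in $\pi_y$ as in $\Pi_v$. In particular $\pi_y$ contains the sign character, and hence is generic \cite{BM}. It is thus induced from twists of Steinberg representations with unlinked segments, whose lengths form the partition $\mu$ attached to $\Phi_v(y)$. Its restriction to the finite Hecke algebra is induced from the sign character of $\mathfrak S_\mu$, and the constituents of this module determine $\mu$. So $\mu=\mu_v$.
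\end{proof}

\section{Dimension Estimate for the Patched Family}

We first add framings. Let $x_1,\dots,x_{r_0}$ generate $\cE$ over $A$. Adjoin to $\Sb$, $A$ and $\cE$ power series variables $z_{v,a}$, for $v\in S$ and $a\le r_0$. Replace $(\Phi_v,N_v)$ by its conjugate under $g_v=1+\sum_az_{v,a}x_a$. We keep the same names, so that now
\[
\dim\Sb=\nu|Q|+r_0|S|.
\]
Parts (1) and (4) of Theorem \ref{patch} remain true. For $y\in Y$, let $\cod y$ be the height of $y$ in $\Sb$.

By \cite[Theorem 1.4.4]{BC}, $\cE$ is a generalized matrix algebra
\[
\cE=\bigoplus_{i,j=1}^kM_{\nu_i\times\nu_j}(\cA_{ij}),\qquad\cA_{ii}=A,\qquad\cA_{ij}\cA_{ji}\subset\m_A\quad(i\neq j).
\]
The group $\Gamma$ acts on $\cE$ by conjugation. For $y\in Y$, write $i\sim_yj$ if $\cA_{ij}\cA_{ji}$ does not vanish at $y$. This is an equivalence relation. Let $\g_y\subset M_\nu(\Omega)$ be the corresponding block diagonal algebra. The quotient of $\cE\otimes k(y)$ by its radical is $\g_y\otimes k(y)$. We write $\varrho_y$ for the quotient map. It is unique up to rescaling the $k$ blocks, and we call a choice a \emph{model}.

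For a product $\g$ of matrix algebras, let $\cX_\g$ be the corresponding product of varieties $\cX_h$, where $q=q_v$ depends on the place in question. It has pure dimension $\dim\g$. On it, $e$ denotes the sum over the factors.

\begin{definition}
A \emph{test point} $\tau$ over $y\in Y$ consists of:
\begin{itemize}
\item a finitely generated extension $\kappa$ of $k(y)$;
\item a generalized matrix algebra $\Lambda=\bigoplus M_{\nu_i\times\nu_j}(\Lambda_{ij})$ over $\Omega$, with $\Lambda_{ii}=\Omega$ and $\dim\Lambda_{ij}\le2$;
\item a surjection $\varrho:\cE\otimes_A\kappa\to\Lambda\otimes_\Omega\kappa$ of generalized matrix algebras, with $\Gamma$-stable kernel.
\end{itemize}
We require $\kappa$ to be algebraic over the field generated by $k(y)$ and the coordinates of $\varrho(\cE)$. Put $\cod\tau=\cod y-\mathrm{trdeg}(\kappa/k(y))$. Let $\td_v\tau$ be the transcendence degree over $\Omega$ of the coordinates of $\varrho(\Phi_v)$ and $\varrho(N_v)$. Let $\td\tau\le\sum_v\td_v\tau$ be that of all these coordinates together.
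\end{definition}

For example, $\varrho_y$ is a test point. Put
\[
\vartheta_{ij}=(d+|S|)\nu_i\nu_j-\sum_{v\mid p}\dim D_{\mathrm{dR},v}(\Hom(R_j,R_i))/\mathrm{Fil}^0,\qquad
\vartheta(\Lambda)=\sum_{i,j}\vartheta_{ij}\dim\Lambda_{ij}.
\]
The Hodge--Tate weights of $R$ are distinct. So if $\dim\Lambda_{ij}=\dim\Lambda_{ji}$ for all $i,j$, then
\begin{equation}\label{sym}
\vartheta(\Lambda)=d\nu+|S|\dim\Lambda.
\end{equation}
Among the pairs of weights of $R_i$ and $R_j$ which involve different weights of $I$, exactly half occur in each order. Hence
\begin{equation}\label{asym}
\bigl|\vartheta_{ij}-|S|\nu_i\nu_j\bigr|\le dm\,n_in_j\qquad(i\ne j).
\end{equation}

\begin{theorem}\label{bound}
There is a bounded integer $c\geq1$ such that every test point satisfies
\[
\cod\tau+\td\tau\ge\vartheta(\Lambda)-c.
\]
\end{theorem}

\begin{proof}
(i) \emph{Passage to a curve.} Choose a finitely generated $A/y$-algebra $B$, with fraction field $\kappa$, over which $\varrho$ is defined and surjective. Representatives $\gamma$ of $\Gamma/\Gamma'$ act on $\Lambda\otimes B$ by automorphisms $\alpha_\gamma$. After inverting an element, the module of continuous differentials of $B$ is free of rank $\dim\Sb-\cod\tau$. We may also assume that it is generated by the differentials of $A$ and of the coordinates of $\varrho(\cE)$.

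A maximal ideal of $B$ lies over a prime of $A$ of dimension at most one. So there is a homomorphism $B\to\Omega((t))$ extending a local homomorphism $A\to\Omega[[t]]$. Let $\mathcal D$ be the space of continuous derivations $B\to\Omega((t))$ which kill the coordinates of all $\varrho(\Phi_v)$, $\varrho(N_v)$ and $\alpha_\gamma$. Then
\begin{equation}\label{Dlow}
\dim\mathcal D\ge\dim\Sb-\cod\tau-\td\tau-O(1).
\end{equation}
Let $\Lambda^\circ\subset\Lambda\otimes\Omega((t))$ be the image of $\cE\otimes\Omega[[t]]$. It is a $\Gamma$-stable lattice. Let $h_v$ be the dimension of the centralizer of $\Phi_v$ and $N_v$ in $\Lambda\otimes\Omega((t))$.

(ii) \emph{Cocycles.} An element $\partial\in\mathcal D$ gives a cocycle $\xi_\partial(g)=\partial\varrho(g)\cdot\varrho(g)^{-1}$ on $\Gamma'$. Its class is $\Gamma$-invariant, because $\partial\alpha_\gamma=0$. Let $h$ be the dimension of the space of these classes.

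Suppose that $\xi_\partial=0$. By Theorem \ref{patch}(2), $\partial$ kills the $s_{u,i}$, so it kills the unframed ring and algebra. It is then determined by the $\partial z_{v,a}$. These are subject to the condition that $\partial\varrho(g_v)\cdot\varrho(g_v)^{-1}$ centralize $\Phi_v$ and $N_v$. Since the $\varrho(x_a)$ span $\Lambda$, and coboundaries form a space of bounded dimension,
\begin{equation}\label{Dup}
\dim\mathcal D\le h+\sum_{v\in S}(r_0-\dim\Lambda+h_v)+O(1).
\end{equation}

Put $W_f=\Lambda^\circ/t^f$. After multiplying $\partial$ by a power of $t$, the map $\varrho+\varepsilon\,\partial\varrho$ takes values in $\Lambda^\circ[\varepsilon]/(\varepsilon^2)$. Modulo $t^f$ it factors through a quotient of $\cE$ of finite length. So $\xi_\partial$ gives a class in $H^1(\Gamma',W_f)^\Gamma=H^1(\Gamma,W_f)$. At each $v\in S$ the corresponding extension is semistable, and its Weil--Deligne representation splits. Thus the class lies in $\mathcal L_v$, where $\mathcal L_v=0$ for $v\nmid p$, and $\mathcal L_v$ is the Bloch--Kato group $H^1_e(F_v,W_f)$ for $v\mid p$. By the theory of elementary divisors,
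\[
h\le\liminf_{f\to\infty}\ h^1_{\mathcal L}(\Gamma,W_f)/f.
\]

(iii) \emph{The count.} We apply \eqref{GW} to $W_f$. The Bloch--Kato exponential sequence \cite{BK} gives
\[
\dim\mathcal L_v-h^0(F_v,W_f)=\dim D_{\mathrm{dR},v}(W_f)/\mathrm{Fil}^0-\dim W_f^{\Phi_v=1,\,N_v=0},
\]
where the first term on the right is omitted for $v\nmid p$. The last dimension is at least $fh_v$.

Let $\varepsilon_i\in\cE$ be the idempotents attached to the eigenvalues of $\phi_u$. They are primitive, and $\tau_u=\sum(1+s_{u,i})\varepsilon_i$ by Theorem \ref{patch}(2). So the coinvariants of $\langle\phi_u,\tau_u\rangle$ in $W_f$ are $\bigoplus\varepsilon_iW_f\varepsilon_i$, of dimension $\nu f$. In particular, taking invariants under $\langle\phi_u,\tau_u\rangle$ is exact on the $t$-adic filtration of $W_f^*(1)$. Therefore $h^1_Q(\Gamma,W_f^*(1))\le f\,h^1_Q(\Gamma,W_1^*(1))$.

In $W_1$ all $\tau_u$ and their conjugates are trivial. So the classes in $H^1_Q(\Gamma,W_1^*(1))$ come from $G_\varnothing$, and Lemma \ref{TW} bounds their dimension. Altogether,
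\[
h\le\nu|Q|+|S|\dim\Lambda-\vartheta(\Lambda)-\sum_vh_v+O(1).
\]
Combining this with \eqref{Dlow} and \eqref{Dup} gives the theorem.
\end{proof}

We say that $y\in Y$ is \emph{special at $v$} if $\varrho_y(\Phi_v,N_v)$ is a special point of $\cX_\nu$ whose special string lies within one simple factor of $\g_y$.

\begin{proposition}\label{nospecial}
Every point of $Y$ is special at fewer than $c(c+1)$ places above $\ell$.
\end{proposition}

\begin{proof}
Let $A_y$ be the strict henselization of $A$ at $y$, and suppose that $y$ is special at $v\mid\ell$. Let $\varepsilon\in\cE\otimes A_y$ be the spectral idempotent of $\Phi_v$ for the special string. It commutes with $N_v$. Modulo the radical it lies in one simple factor, so $\varepsilon(\cE\otimes A_y)\varepsilon$ is a matrix algebra over $A_y$. We obtain a quiver representation $(V_t,N)$ over $A_y$ with an endomorphism $X$. It deforms $\Delta^{\oplus2}\oplus\Delta'^{\oplus2}$ with $X=0$.

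Let $t_0<t_1$ be the ends of $\Delta\cup\Delta'$. The modules $V_{t_0}$ and $V_{t_1}$ have rank two. By Theorem \ref{patch}(4) and (F2), at every point of $\Spec A_y$ the eigenvalues of this block support two segments of the length of $\Delta\cup\Delta'$. So $X$ has the same characteristic polynomial on $V_{t_0}$ and on $V_{t_1}$. The traceless parts of these two endomorphisms, together with $N^{t_1-t_0}:V_{t_0}\to V_{t_1}$, define a morphism
\[
\omega_v:\Spec A_y\longrightarrow\cG
\]
sending the closed point to the vertex.

Let $y'$ be any point mapping to the vertex. Then $N^{t_1-t_0}=0$ at $y'$, and a comparison of ranks shows that the quiver representation is still $M=\Delta^{\oplus2}\oplus\Delta'^{\oplus2}$. Moreover $X$ acts on $V_{t_0}$ and $V_{t_1}$ by one and the same scalar. The map $\End M\to\End V_{t_0}\times\End V_{t_1}$ is onto, so this is a condition of codimension $7$ on $X$. Hence the points of $\cX_{\g_{y'}}$ with a direct summand of this kind form a set of codimension at least $7$, and
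\begin{equation}\label{seven}
\td_v\varrho_{y'}\le\dim\g_{y'}-7.
\end{equation}

Suppose now that there are $c+1$ disjoint sets $\Sigma_1,\dots,\Sigma_{c+1}$, each of $c$ places, at which $y$ is special. Let $\Of$ be the completed strict henselization of $\Sb$ at $y$. Let $Z_j\subset\Spec\Of$ be the part of $Y$ on which $\omega_v$ is the vertex for all $v\in\Sigma_1\cup\dots\cup\Sigma_j$. It is set-theoretically defined by $l_j=d\nu-1+7cj$ equations.

Write $\dim Z_j=\dim\Of-l_j+\epsilon_j$. The $\epsilon_j$ are nonnegative and nondecreasing. By Theorem \ref{bound}, \eqref{sym} and \eqref{seven}, $Z_j$ has codimension at least $d\nu+7cj-c$, so $\epsilon_j<c$. Thus $\epsilon_j=\epsilon_{j+1}$ for some $j\le c$.

Cut $Z_j$ by a system of parameters of $Z_{j+1}$. The result $Z$ has dimension at least $7c$. The $\omega_v$ with $v\in\Sigma_{j+1}$ make it finite over the completion of $\cG^c$, so it surjects onto this completion. It is defined by $l$ equations, where $\dim\Of-l=7c-\epsilon_j>5c$. This contradicts Lemma \ref{cone}.
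\end{proof}

\section{Proof of Theorem \ref{main}}

Put $c_1=\max(n\,c(n),n^2)$, with $c(n)$ as in Theorem \ref{local}. Take $m>C(Cc_1+n^2)$, where we may assume $C\geq1$. We shall reach a contradiction for large $d$, in five steps.

\medskip
(i) \emph{A stable subvariety.} Let $Y_0\subset Y$ be the closed set on which $\cA_{ij}\cA_{ji}$ vanishes for all $i\ne j$, and on which the diagonal blocks of all $\Phi_v$ and $N_v$ keep their values at the closed point. Let $z$ be a generic point of $Y_0$. Put $\fl=\g_z=\prod_iM_{\nu_i}$. Theorem \ref{bound} gives
\begin{equation}\label{zlow}
\cod z\ge\vartheta(\fl)-c.
\end{equation}

A \emph{branch} is a local ring $B$ obtained as follows. Take a prime $y\subset z$, form the integral closure of $A_z/y$ in a finite extension of its fraction field, where $A_z$ is now the ordinary localization, and localize at a maximal ideal. We put $\cod B=\cod y$. A \emph{cut} of $B$ is a localization, at a maximal ideal, of the normalization of $B/\fq$ for a prime $\fq$ of height one. It is again a branch, with $\cod$ larger by one.

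Write $\sim$ and $\g$ for $\sim_y$ and $\g_y$. A model of $\varrho_y$ makes $\cA_{ij}B$ a nonzero fractional ideal for $i\sim j$. We say that a prime $\fq$ of $B$ has \emph{generic type} if its equivalence relation is $\sim$. At such a prime the ideals $\cA_{ij}B_\fq$ are principal, and $\cA_{ij}\cA_{jl}B_\fq=\cA_{il}B_\fq$.

Attach to $B$ two numbers: the number of classes of $\sim$, and the number of pairs $i\sim j$ for which $\cA_{ij}B$ is principal. Under a cut this pair does not decrease lexicographically, and it takes at most $k^3$ values. Start from a component of $Y$ through $z$. Given any function $\Psi$, we then reach a branch $B$ by some number $c'$ of cuts, bounded in terms of $\Psi$ and $k$, such that no $\Psi(c')$ further cuts change the pair. We fix $\Psi\geq1$, depending only on $n$, $m$ and $C$, large enough for the three uses below. We fix $B$ accordingly. Then $c'$ is bounded, and
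\begin{equation}\label{codB}
\cod B\le d\nu+c'.
\end{equation}

Write $i\preceq j$ if $i\sim j$ and $\cA_{ij}B$ is principal. All primes of height one have generic type, so the divisor of $\cA_{il}B$ is the sum of those of $\cA_{ij}B$ and $\cA_{jl}B$. Rescale the model along a spanning forest of the relation $\preceq$. Then $\cA_{ij}B=B$ whenever $i\preceq j$, and $\preceq$ is a partial order. If $i\preceq j$, then $\cA_{il}\cA_{lj}\subset\m_B$ unless $i\preceq l\preceq j$, since factors of the unit ideal are principal.

Let $\h=\fl\oplus\n\subset\g$ be the algebra of blocks $(i,j)$ with $i\preceq j$. Reducing these blocks modulo $\m_B$ defines a homomorphism
\[
\overline\varrho:\cE\longrightarrow\h\otimes B/\m_B.
\]
For $v\in S$, let $\overline\sigma_v$ be the point $\overline\varrho(\Phi_v,N_v)$ of the scheme $\cX_\g$. Its diagonal blocks are the $R_i|_v$. Put $e_v=e(\overline\sigma_v)$, and let $\beta_v$ be the dimension of the closure of $\overline\sigma_v$.

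\begin{lemma}\label{cut}
Take $j\le\Psi(c')$ elements, each lying either in $\m_B$ or in some $\cA_{il}B$ with $i\sim l$ and $i\not\preceq l$. Then they all vanish at some prime of $B$ of generic type and height at most $j$.

In particular, for any set $\Sigma\subset S$ with $(4\nu^2+1)|\Sigma|\le\Psi(c')$, there are a prime $y$ of generic type and a model $\cE\to\g\otimes B_y$ with the following properties. The model has the same $\h$-blocks as before, and the resulting maps $\sigma_v:\Spec B_y\to\cX_\g$ send $y$ to $\overline\sigma_v$ for all $v\in\Sigma$.
\end{lemma}

\begin{proof}
We treat the elements in turn, making at most one cut for each. The relations $\sim$ and $\preceq$ do not change. A nonzero element of the maximal ideal lies in a prime of height one. If $x\ne0$ lies in a non-principal ideal $\cA_{il}B$, then $x^{-1}\cA_{il}\not\subset B$. By normality, $x$ fails to generate $\cA_{il}B$ at some prime of height one, and we cut along it.

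For the second assertion, apply this to the entries of $\Phi_v$ and $N_v$ outside $\h$, and to at most $2\nu^2+1$ polynomials in the entries inside $\h$ which define the closure of $\overline\sigma_v$ as a set. Then rescale by factors which are constant on the connected components of $\preceq$, so that all $\cA_{ij}B_y$ with $i\sim j$ become $B_y$. The point $\sigma_v(y)$ lies in the closure of $\overline\sigma_v$ and specializes to it, so the two are equal.
\end{proof}

\medskip
(ii) \emph{The points $\overline\sigma_v$ are almost rigid.} Let $\overline\sigma_{v,a}$ be the components of $\overline\sigma_v$ in the simple factors of $\g$. We claim that, for all but boundedly many $v\mid\ell$,
\begin{equation}\label{good}
\bigcup_a\mu(\overline\sigma_{v,a})=\mu_v\qquad\text{and}\qquad e_v\le c_1m.
\end{equation}

Suppose not. Take $c'+c+1$ disjoint sets $\Sigma_1,\Sigma_2,\dots$, each of $c(c+1)$ places where \eqref{good} fails, and apply Lemma \ref{cut} to their union. Let $\xi_j$ be the image of $y$ in the product of the varieties $\cX_\g$ over $\Sigma_1\cup\dots\cup\Sigma_j$, and let $d_j$ be its codimension. Let $Z_j\subset\Spec B_y$ be the fibre over $\xi_j$, and write
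\[
\dim Z_j=\dim B_y-d_j+\epsilon_j.
\]
Then $\epsilon_0=0$, and the $\epsilon_j$ are nondecreasing. Apply Theorem \ref{bound} at the generic point of a largest component of $Z_j$. With \eqref{sym} it gives $\cod B+d_j-\epsilon_j\ge d\nu+d_j-c$. So $\epsilon_j\le c'+c$, and $\epsilon_j=\epsilon_{j+1}$ for some $j$.

Let $\mathbb X$ be the product of the $\cX_\g$ over $\Sigma_{j+1}$, base changed to $k(\xi_j)$ and localized at $\xi_{j+1}$. The local morphism $Z_j\to\mathbb X$ satisfies $\dim Z_j=\dim\mathbb X+\dim Z_{j+1}$. Complete both sides, extend the residue fields to a common algebraically closed field, and cut $Z_j$ by a system of parameters of $Z_{j+1}$. The map becomes finite, so it surjects onto an irreducible component $\mathfrak B$ of the completed target.

The component $\mathfrak B$ lies over some component $\prod_{v,a}C_{\mu_{v,a}}$ of $\mathbb X$. Theorem \ref{patch}(4), applied over its generic point, gives $\bigcup_a\mu_{v,a}=\mu_v$. On the other hand, (F2) gives $\mu_{v,a}\le\mu(\overline\sigma_{v,a})$ and $\bigcup_a\mu(\overline\sigma_{v,a})\le\mu_v$. So $\mu_{v,a}=\mu(\overline\sigma_{v,a})$, and the first half of \eqref{good} holds on $\Sigma_{j+1}$. Therefore $e_v>c_1m$ on $\Sigma_{j+1}$.

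By Theorem \ref{local}(1), the product $\prod C_{\mu_{v,a}}$ is geometrically unibranch at $\xi_{j+1}$. Hence the image of $Z_j$ contains every generization of $\xi_{j+1}$ in this product. Each $\overline\sigma_{v,a}$ is an iterated extension of representations $R_i|_v=(r_i|_v)^{\oplus m}$. So its strings have at most $n$ eigenvalues and satisfy $X^n=0$. Theorem \ref{local}(2) thus applies, for each $v\in\Sigma_{j+1}$, to at least one $a$. We obtain a point of $Z_j$ whose image in $Y$ is special at all $c(c+1)$ places of $\Sigma_{j+1}$. This contradicts Proposition \ref{nospecial}, and proves the claim.

For $v$ above $\cP\smallsetminus\{\ell\}$ we have $e_v\le n^2m$, by Lemma \ref{aux}(3) and (F3). So $e_v\le c_1m$ for all but boundedly many $v\in S$.

Let $\cS_v\subset\cX_\g$ be the variety of Lemma \ref{link} for the order $\preceq$ and the diagonal blocks $R_i|_v$. Let $\cS_v'$ be a component of it containing $\overline\sigma_v$. Then
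\begin{equation}\label{Sall}
\dim\cS'_v\ge\dim\n.
\end{equation}
Suppose that $v$ is defective and satisfies \eqref{good}. The monodromy of $R|_v$ has Jordan type strictly smaller than $\mu_v$. By the first half of \eqref{good}, the sum of the $R_i|_v$ over some class of $\sim$ is not rigid. This sum is an $m$-fold multiple, so its invariant $e$ is at least $m^2$, which exceeds $e_v$. By Lemma \ref{link}, some $H_{ij}$ with $i\prec j$ is nonzero. The dimension of each $H_{ij}$ is a multiple of $m^2$, so
\begin{equation}\label{Sdef}
\dim\cS'_v\ge\dim\n+m^2.
\end{equation}

\medskip
(iii) \emph{Test points at the boundary.}

\begin{lemma}\label{limit}
Let $\fq$ be a prime of $B$ of generic type, and put $V=\Spec B/\fq$ and $\cod V=\cod B+\mathrm{ht}\,\fq$. Let $\Sigma\subset S$ be a set of places at which the diagonal blocks of $\Phi_v$ and $N_v$ are constant on $V$. Then there is a test point $\tau=(\kappa,\Lambda,\varrho)$ over $z$, with $\kappa\supset B/\m_B$, such that:
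\begin{enumerate}
\item $\dim\Lambda_{ij}$ is $1$ for $i\sim j$ and $0$ otherwise, and projection to the blocks of $\h$ is a homomorphism $\Lambda\to\h$ carrying $\varrho$ to $\overline\varrho$;
\item $\varrho$ kills every element of $\cA_{ij}$ which vanishes at $\fq$;
\item $\cod\tau+\sum_{v\notin\Sigma}\td_v\tau\le\cod V+|S\smallsetminus\Sigma|\dim\g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a model at $\fq$ with the given $\h$-blocks. For $i\sim j$, the $\cA_{ij}$ generate nonzero fractional ideals of $\Of_V=B/\fq$. Choose a discrete valuation centred at the closed point of $V$, or the trivial one if $V$ is a point. Let $a_{ij}$ be its minimum on $\cA_{ij}$. Then $a_{ij}+a_{jl}\ge a_{il}$, $a_{ij}+a_{ji}>0$ for $i\ne j$, and $a_{ij}=0$ for $i\preceq j$.

Let $\Lambda_t$ be the algebra $\g[t]$ in which the product of the blocks $(i,j)$ and $(j,l)$ is multiplied by $t^{a_{ij}+a_{jl}-a_{il}}$. Let $\Lambda$ be its fibre at $t=0$. Put
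\[
\widetilde V=\Spec\Of_V[t,\ t^{-a_{ij}}\cA_{ij}\ (i\sim j)].
\]
This is an integral scheme. The formula $\varrho(x)_{ij}=t^{-a_{ij}}x_{ij}$ defines a homomorphism from $\cE$ to $\Lambda_t$ over $\widetilde V$.

Extend the valuation by the Gauss rule, giving $t$ the value $1$. Its centre on $\widetilde V$ lies in $\{t=0\}$ and over the closed point of $V$, and $\varrho$ is surjective there. Let $\tau$ be a generic point of the fibre of $\{t=0\}$ over the closed point, chosen to specialize to this centre. Near $\tau$ the map $\varrho$ is a surjection onto a free module, and generically it is the quotient by the radical. So its kernel is $\Gamma$-stable, and $\tau$ is a test point. It satisfies (1) and (2) by construction.

For $v\in S$, let $\mathbb T_v$ be the closure of the image of $\widetilde V$ under $(t,\varrho(\Phi_v),\varrho(N_v))$. It is irreducible of dimension at most $\dim\g+1$, and $t$ is nonconstant on it. So its fibre at $t=0$ has dimension at most $\dim\g$. In that fibre, near the image of $\tau$, the closure of this image is set-theoretically defined by $\dim\g-\td_v\tau$ equations.

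Impose $t=0$ and these equations, for all $v\notin\Sigma$, on the local scheme of $\widetilde V$ at $\tau$. Where $t=0$, all $\cA_{ij}\cA_{ji}$ with $i\ne j$ vanish. The other equations force the diagonal blocks of $\Phi_v$ and $N_v$ to be constant. So the resulting set maps to $Y_0$. Since $z$ is a generic point of $Y_0$, it maps to the closed point of $V$, and therefore it is $\{\tau\}$. By Krull's theorem,
\[
\mathrm{ht}\,\tau\le1+\sum_{v\notin\Sigma}(\dim\g-\td_v\tau).
\]
The dimension formula gives $\cod\tau=\cod V-1+\mathrm{ht}\,\tau$, and (3) follows.
\end{proof}

\medskip
(iv) \emph{A lower bound for the $\beta_v$.} We claim that
\begin{equation}\label{betalow}
\beta_v\ge\dim\cS_v'-e_v
\end{equation}
for all but at most $c'+c$ places $v\in S$. Suppose that it fails on a set $\Sigma$ of $c'+c+1$ places. Apply Lemma \ref{cut} to $\Sigma$, and let $\fq\subset y$ be a generic point of the locus where $\sigma_v\in\cS'_v$ for all $v\in\Sigma$. By (F3) and Serre's inequality for heights over a regular ring \cite[Chapter V]{Ser},
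\[
\mathrm{ht}\,\fq\le\sum_{v\in\Sigma}(\dim\g+e_v-\dim\cS'_v).
\]
Apply Lemma \ref{limit} to $\fq$ and $\Sigma$. For $v\in\Sigma$, the entries of $\varrho(\Phi_v)$ and $\varrho(N_v)$ outside $\h$ vanish, so $\td_v\tau=\beta_v$. Theorem \ref{bound} and \eqref{sym} now give
\[
\cod B+\mathrm{ht}\,\fq+\sum_{v\in\Sigma}\beta_v\ge d\nu+|\Sigma|\dim\g-c.
\]
With \eqref{codB} this yields $\sum_{v\in\Sigma}(\dim\cS_v'-e_v-\beta_v)\le c'+c$. Each term is at least $1$, so this is impossible.

We now sum \eqref{betalow} over $S$. We use \eqref{Sall}, \eqref{Sdef} and Lemma \ref{aux}, and the trivial bound $\beta_v\geq0$ at the boundedly many exceptional places. The result is
\begin{equation}\label{lower}
\sum_{v\in S}\beta_v\ge|S|\dim\n+\frac{d}{C}\,m^2-Cc_1dm-O(1).
\end{equation}

\medskip
(v) \emph{An upper bound for the $\beta_v$.} Let $\tau_1=(\kappa_1,\Lambda_1,\varrho_1)$ be given by Lemma \ref{limit} with $\fq=0$ and $\Sigma=\varnothing$. For each pair $i\sim j$ with $i\not\preceq j$, choose $x_{ij}\in\cA_{ij}$ with $\varrho_1(x_{ij})\ne0$. By Lemma \ref{cut}, all $x_{ij}$ vanish at a prime $\fq$ of generic type and height at most $k^2$. Let $\tau_2$ be given by Lemma \ref{limit} for this prime and $\Sigma=\varnothing$. By \eqref{codB} and \eqref{sym},
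\begin{equation}\label{two}
\cod\tau_i+\sum_v\td_v\tau_i\le\vartheta(\g)+O(1)\qquad(i=1,2).
\end{equation}

Let $\kappa$ be the residue field at a generic point of $\Spec(\kappa_1\otimes_{B/\m_B}\kappa_2)$. On the blocks of $\h$ the maps $\varrho_1$ and $\varrho_2$ agree. On every other block of $\g$ they are linearly independent, because $\varrho_2(x_{ij})=0$. So $(\varrho_1,\varrho_2)$ maps $\cE\otimes\kappa$ onto $(\Lambda_1\times_\h\Lambda_2)\otimes\kappa$. This is a test point $\tau$, with
\begin{gather*}
\vartheta(\Lambda_1\times_\h\Lambda_2)=2\vartheta(\g)-\vartheta(\h),\qquad\cod\tau=\cod\tau_1+\cod\tau_2-\cod z,\\
\td_v\tau\le\td_v\tau_1+\td_v\tau_2-\beta_v.
\end{gather*}
The last inequality holds because both sets of coordinates contain those of $\overline\sigma_v$. Theorem \ref{bound} and \eqref{two} give
\[
\cod z+\sum_v\beta_v\le\vartheta(\h)+O(1).
\]
Subtracting \eqref{zlow} and using \eqref{asym}, we find
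\begin{equation}\label{upper}
\sum_{v\in S}\beta_v\le\vartheta(\h)-\vartheta(\fl)+O(1)\le|S|\dim\n+dn^2m+O(1).
\end{equation}

Together, \eqref{lower} and \eqref{upper} say that
\[
dm\Bigl(\frac mC-Cc_1-n^2\Bigr)\le O(1).
\]
The bracket is positive by the choice of $m$, and the right side does not depend on $d$. Since $d$ can be arbitrarily large, this is a contradiction. Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is immediate. In (2), $\rec^T(\pi_v)$ is indecomposable, so $r_\iota(\pi)$ is indecomposable. Being semisimple, it is irreducible.

In (3), semistability and $N^{n-1}\ne0$ follow from the theorem. In weight zero the Hodge--Tate weights are $0,\dots,n-1$ at every embedding. The Frobenius slopes increase in steps of $1$ along the filtration by the submodules $\ker N^j$ of $D_{\mathrm{st}}$. By weak admissibility they are also $0,\dots,n-1$. So the Newton number of $\ker N^j$ is the least possible Hodge number of a submodule of rank $j$. Each $\ker N^j$ is therefore weakly admissible, with weights $0,\dots,j-1$. These submodules give the ordinary filtration.
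\end{proof}

\end{document}
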